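\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Sp}{\mathbf{Sp}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Nat}{Nat}
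\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\sd}{sd}

\title[Finite wrapped Floer cohomology in positive characteristic]{Lagrangian discs with finite-dimensional wrapped Floer cohomology in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A folklore question asks whether the wrapped Floer cohomology of a connected non-compact exact Lagrangian must be either zero or infinite-dimensional. We show that the answer is no over every field of positive characteristic. For instance, there is a Lagrangian disc in a Weinstein domain whose wrapped Floer cohomology over $\F_2$ has rank two. The domains are obtained by localizing the directed Fukaya category of a Fermat cubic. Their mirrors are built from Baumslag--Solitar groups, and have an inverse Serre functor which pushes a finite-dimensional module up a cyclotomic tower.
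\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $L$ be an exact Lagrangian with non-empty Legendrian boundary in a Liouville domain $M$. Its wrapped Floer cohomology $HW^\ast(L,L;\K)$ is computed from the cochains of $L$ and the Reeb chords of $\partial L$ \cite{AS}. In computed examples, either everything cancels or infinitely many chords survive. Ganatra records the resulting folklore question, over an arbitrary field $\K$, as \cite[Question 1]{Gan21}.

\begin{question}
If $L$ is connected, must $HW^\ast(L,L;\K)$ be either zero or infinite-dimensional?
\end{question}

A positive answer over a single field, say $\F_2$, would imply Arnol'd's chord conjecture for $\partial L$; compare \cite{Rit}. The closest general result is Ganatra's theorem that if $M$ is Weinstein and $L$ is a non-zero object, then $HW^\ast(K,L)$ is infinite-dimensional for \emph{some} Lagrangian $K$ \cite{Gan21}. Without exactness the alternative is known to fail \cite{RS}. For recent categorical approaches to the chord conjecture, see \cite{HSW, Rab}. In this paper we answer the question negatively in every positive characteristic.

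\subsection{Motivation: directed categories, localization and recurrence}

Keating \cite{Kea} computed the wrapped Fukaya categories of the Milnor fibres of cusp and simple elliptic singularities in three steps. One matches a directed Fukaya category with an exceptional collection. One uses the Fukaya category of the fibre to tie wrapping to the Serre functor. Finally, one localizes on both sides. The method builds on work of Seidel and Abouzaid--Seidel, and was extended to log Calabi--Yau surfaces in \cite{HK}.

We run this strategy backwards. We first design a category, then present it as a localization of a directed Fukaya category, and then carry out the same localization on a Weinstein domain. As wrapping corresponds to the inverse Serre functor $S^{-1}$, we need an object $E$ with finite-dimensional endomorphisms which never returns: $\Ext^\ast(E,S^{-j}E)=0$ for all $j\geq 1$.

The natural candidate is a point of a variety which is moved along an infinite orbit. Over $\overline{\F}_p$ there are no such points, as every point is periodic under every automorphism. More generally, a finitely generated $\F_p$--algebra has only finitely many modules of each dimension. The objects $S^{-j}E$ therefore have to grow, and our main task is to make them grow without ever coming back to $E$. This difficulty is specific to positive characteristic, which is the only case we consider.

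\subsection{Statement of results}

\begin{theorem}\label{thm:main}
Let $\cP$ be a non-empty finite set of primes. For all sufficiently large $n$, there is a simply connected Weinstein domain $M$ of dimension $2n$, with $c_1(M)=0$, and a Lagrangian cocore disc $L\subset M$, such that
\[
0<\dim_\K HW^\ast(L,L;\K)<\infty
\]
for every field $\K$ whose characteristic belongs to $\cP$. For $\cP=\{2\}$ one can arrange that
\[
HW^\ast(L,L;\F_2)\cong H^\ast(S^3;\F_2)
\]
as graded vector spaces.
\end{theorem}

The coefficients are untwisted, and the dimension is the total one, summed over all degrees. The geometric part of the proof is a general realization statement, Theorem \ref{thm:realization}.

\begin{remark}
The pair $(M,L)$ depends on $\cP$, and we do not obtain an example over $\Z$. Nor do we address the analogous question for symplectic cohomology. See Section \ref{sec:questions}.
\end{remark}

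\subsection{Outline of proof}

In Section \ref{sec:cubic} we start from the directed Fukaya category of $z_1^3+\dots+z_m^3$, whose modules are diagrams on an $m$--dimensional cube. Using its fibre, we build a Weinstein domain $\overline M$ with one critical handle for each face of the cube. Its wrapped Fukaya category is a Calabi--Yau completion, in the sense of Keller \cite{Kel}, of the directed category (Proposition \ref{prop:completion}). Results of this kind for Milnor fibres are due to Lekili and Ueda \cite{LU}.

In Section \ref{sec:sketches} we show that any category given by a suitable finite presentation is obtained from the cube by killing some of its faces (Proposition \ref{prop:cube}). This is in the spirit of the universality theorems of Neeman--Ranicki--Schofield \cite{NRS} and Efimov \cite{Efi}.

Section \ref{sec:example} contains the example. The growing modules are functions on the primitive roots of unity of order $\ell^N$, for an auxiliary prime $\ell$. Modulo Frobenius, these roots form a union of circles. Passing from $N$ to $N+1$ gives an $\ell$--fold cover, which is an isomorphism on $\F_p$--homology but not an equivalence on local systems. We repair this by coupling two such towers so that the sum of their levels is constant, as in the horocyclic product of two trees \cite{DL}. The circles are then replaced by their join, in which they are null-homotopic. The resulting spaces have equivalent categories of local systems, and $S^{-1}$ moves from each one to the next (Proposition \ref{prop:wandering}).

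In Section \ref{sec:localization} we remove from $\overline M$ the handles corresponding to the killed faces, as in \cite{LS}, and conclude.

\subsection*{Conventions}
All categories, tensor products, limits and morphism spaces are derived, and gradings are cohomological. For a dg algebra $A$ we write $D(A)$ for its derived category. For a bimodule $N$ we write $N^!=\Hom_{A^e}(N,A^e)$ for its dual and $T_A(N)$ for its tensor algebra. If $A$ is smooth, we set $S^{-1}=A^!\otimes_A-$.

\section{A distinguished Weinstein domain}\label{sec:cubic}

\subsection{Background on wrapped Fukaya categories}

We use the following results, which hold over any field. Equivalences are Morita equivalences.

\begin{enumerate}
\item[(F1)] \emph{Generation.} For a Weinstein pair $(X,F)$, the category $\W(X,F)$ agrees with the one stopped at the core of $F$. It is generated by cocores and linking discs, and the functor $\W(F)\to\W(X,F)$ sends cocores to linking discs \cite{CDGG}, \cite[Theorem 1.13]{GPS}.
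\item[(F2)] \emph{K\"unneth formula.} The category of a product of Weinstein pairs, or sectors, is the tensor product of the categories of the factors. This is compatible with inclusions of sectors in either factor. Products of cocores and linking discs are cocores or linking discs \cite[Theorem 1.5 and Section 8]{GPS}.
\item[(F3)] \emph{Gluing.} If $X$ is obtained by gluing Weinstein pairs $(X_1,F)$ and $(X_2,F)$, then $\W(X)$ is the homotopy pushout of $\W(X_1,F)\leftarrow\W(F)\to\W(X_2,F)$ \cite[Theorem 1.28]{GPS}.
\item[(F4)] \emph{Localization.} Removing critical handles from a Weinstein domain replaces its category by the quotient by their cocores \cite[Section 11]{GPS}.
\item[(F5)] \emph{Duality.} If $X$ is a Weinstein manifold of dimension $2n$, then $\W(X)$ is smooth and $\W(X)^!\cong\W(X)[-n]$ \cite{Gan13}; see also the account in \cite{Gan21}.
\item[(F6)] \emph{Spheres.} For $k\geq 3$, a fibre of $T^\ast S^k$ has endomorphism algebra $\K[t]$, free on one generator of degree $1-k$ \cite{Abo}.
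\end{enumerate}

\subsection{The Fermat cubic and its directed category}

Fix $m\geq 2$, and let
\[
V=\{z_1^3+\dots+z_m^3=1\}\subset\C^m
\]
carry the restriction of the radial Liouville form. For $m=3$ this is the Milnor fibre $\mathcal T_{3,3,3}$ of \cite{Kea}. Let $\Lambda\subset V$ be the locus where every $z_i^3$ is real and non-negative. This is Pham's join of $m$ copies of $\mu_3$ \cite{Pha}.

\begin{lemma}
The function $\rho=|z|^2$ is Morse on $V$, and the stable manifolds of its critical points are the open simplices of $\Lambda$.
\end{lemma}

\begin{proof}
At a critical point, $\bar z_i=\kappa z_i^2$ for some $\kappa\in\C$. Multiplying by $z_i$ and summing gives $\kappa=\rho>0$. Hence the critical points are the barycentres of the simplices of $\Lambda$.

Near a barycentre $b$, write $z_i=b_i(1+w_i)$ whenever $b_i\neq 0$. The equation of $V$ gives $\sum w_i=-\sum w_i^2$ up to terms of third order. So the quadratic part of $\rho$ is
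\[
\sum_{b_i\neq0}|b_i|^2\big(3(\mathrm{Im}\,w_i)^2-(\mathrm{Re}\,w_i)^2\big)+\sum_{b_i=0}|z_i|^2 \qquad\text{on } \Big\{\sum w_i=0\Big\}.
\]
It is non-degenerate, and its negative eigenspace is tangent to the simplex of $b$.

Each open simplex is open in the fixed locus of a group of isometries preserving $\rho$, generated by a conjugation and by rotations of the vanishing coordinates. Its boundary lies in smaller fixed loci. Thus it is invariant under the gradient flow, and contains the stable manifold of its barycentre. As $\Lambda$ is compact and invariant, each of its points lies in some stable manifold.
\end{proof}

Each ray from the origin meets $V$ at most once, and is never tangent to it. A large sublevel set of $\rho$ in $V$ is therefore a Weinstein hypersurface in the boundary of a star-shaped domain, with core $\Lambda$. The cone over $\Lambda$ is a product of tripods, so $(\C^m,\Lambda)$ is the product of $m$ discs with three stops.

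Modules over the category of a disc with three stops are arrows $X_0\to X_1$ in $D(\K)$. The three linking discs, suitably graded, corepresent $X_0$, $X_1$ and the fibre of the arrow. By (F1) and (F2), modules over $\W(\C^m,V)$ are therefore diagrams on the cube $\square^m$ of subsets of $\{1,\dots,m\}$:
\begin{equation}\label{eq:cube}
\Mod\W(\C^m,V)\cong\Fun(\square^m,D(\K))=D(C),\qquad C=(\K A_2)^{\otimes m}.
\end{equation}
Here $C$ is the directed algebra of the Fermat cubic \cite{FU}. The $3^m$ top simplices of $\Lambda$ correspond to the faces $r=[U,U']=\{U\subset U''\subset U'\}$ of the cube. We write $b_r$ for the associated cocore of $V$, and $D_r$ for the linking disc. Then $\Hom(D_r,X)$ is the total fibre of $X$ over the face $r$.

\subsection{Closing up the stop}

Fix $k\geq3$ and put $n=m+k$. View $T^\ast S^k$ as the ribbon of the real unit sphere in the boundary of $\C^{k+1}$; the associated sector is $T^\ast D^{k+1}$. Let $\overline M$ be the Weinstein domain of dimension $2n$ obtained by gluing the pairs
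\[
(\C^m\times T^\ast S^k,\ V\times T^\ast S^k)\qquad\text{and}\qquad(V\times\C^{k+1},\ V\times T^\ast S^k).
\]
Both ambient manifolds are subcritical. The gluing attaches a handle of index $i+1$ for each handle of index $i$ of $V\times T^\ast S^k$ \cite{Avd, Eli}. So the critical handles of $\overline M$ are indexed by the faces $r$. The cocore $L_r$ is the product of $b_r$ with a fibre of $T^\ast(S^k\times[0,1])$.

The space $\overline M$ is homotopy equivalent to the join $V\ast S^k$, a wedge of $n$--spheres. One may think of it as a model for the Milnor fibre of a stabilization of the cubic, though we shall not use this.

\subsection{The wrapped Fukaya category of $\overline M$}

\begin{proposition}\label{prop:completion}
For all sufficiently large $k$, the category $\W(\overline M)$ is equivalent to $\Pi=T_C(C^![n-1])$, in such a way that $L_r$ corresponds to $\Pi\otimes_CD_r$.
\end{proposition}

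We deduce this from a connectivity estimate and the following rigidity statement.

\begin{lemma}\label{lem:rigidity}
Let $\iota:C\to\Pi$ be a map of dg algebras whose cone has cohomology in degrees $\leq-e$, where $m\leq e<n\leq 2e$. Suppose that $\Pi$ is smooth and $\Pi^!\cong\Pi[-n]$. Then $\Pi\cong T_C(C^![n-1])$ under $C$.
\end{lemma}

\begin{proof}
The algebra $\Pi$ has no cohomology in positive degrees, and $H^0(\Pi)=C$. This gives a retraction $\Pi\to C$ of $\iota$, whose fibre $\mathfrak a$ lies in degrees $\leq-e$. So does the $C$--bimodule $N=C\otimes_\Pi\mathfrak a$, and we have $C\otimes_\Pi C\cong C\oplus N[1]$. This bimodule is the base change of the diagonal of $\Pi$. Hence it is perfect, and its dual is its shift by $-n$:
\[
C^!\oplus(N[1])^!\ \cong\ N[1-n]\oplus C[-n].
\]
The diagonal of $C$ has projective dimension $m$, so $C^!$ is a complex of projectives in degrees $0,\dots,m$. The bimodule $N[1]$ is a bounded complex of projectives in degrees $\leq-e-1$. Thus on each side the first summand lies in degrees $\leq e$, and the second in degrees $>e$. Truncating gives $N\cong C^![n-1]$.

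Now consider the triangle $\mathfrak a\otimes_\Pi\mathfrak a\to\mathfrak a\to N$ of $C$--bimodules. The bimodule $N$ is a complex of projectives in degrees $\geq1-n$, whereas $(\mathfrak a\otimes_\Pi\mathfrak a)[1]$ lies in degrees $\leq-2e-1$. So there is a section $N\to\mathfrak a$. The induced map $\Pi\otimes_CN\to\mathfrak a$ becomes invertible after applying $C\otimes_\Pi-$. As both sides are bounded above, it is invertible. Therefore $\Pi\cong C\oplus(\Pi\otimes_CN)$. The cone $Z$ of $T_C(N)\to\Pi$ then satisfies $Z\cong Z\otimes_CN$. It is bounded above, so it vanishes.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:completion}]
Let $\B=\W(V)$. By (F2), (F3) and (F6), $\W(\overline M)$ is the homotopy pushout of a diagram
\[
C[t]\xleftarrow{\ g\ }\B[t]\longrightarrow\B .
\]
The right-hand arrow is induced by the inclusion $V\times T^\ast(S^k\times[0,1])\subset V\times T^\ast D^{k+1}$, so it is $t\mapsto0$. All we need to know about $g$ is that it sends $b_r$ to $D_r\otimes\K[t]$.

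Let $\Pi$ be the endomorphism algebra of the image of the free $C[t]$--module. This object generates, and $L_r$ corresponds to $\Pi\otimes_CD_r$. Since $\B[t]$ is the tensor category of the bimodule $\B[k-1]$, the pushout is obtained from $C[t]$ by freely adjoining a null-homotopy of a bimodule map $Q[k-1]\to C[t]$, where $Q=C[t]\otimes_\B C[t]$. Thus $\Pi$ has an exhaustive increasing filtration whose graded pieces are the tensor powers of $Q[k]$ over $C[t]$.

By (F1) and (F5), the diagonal of $\B$ is a summand of a finite extension of shifts of the bimodules represented by pairs $(b_r,b_{r'})$. These shifts do not depend on $k$, and $\K[t]$ lies in degrees $\leq0$. Hence $Q$ lies in degrees $\leq c$, for some $c\geq1$ independent of $k$. For $k\geq c$, the cone of $C\to\Pi$ then lies in degrees $\leq c-k$. Once $k\geq m+2c$, Lemma \ref{lem:rigidity} applies with $e=k-c$, using (F5) for $\overline M$.
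\end{proof}

\section{Presenting categories as localizations of the cube}\label{sec:sketches}

\subsection{Sketches}

Fix a prime $\ell$. A diagram of complexes over $\F_p$ need not come from a diagram of spaces, so we set up our presentations over the sphere. Let $\Sp$ be the stable $\infty$--category of spectra with $\ell$ inverted, and $\Sph$ its unit. An object is \emph{finite} if it is built from $\Sph$ by finitely many shifts and cones. A diagram is finite if its values are.

\begin{definition}
A \emph{sketch} $\Sigma$ is a finite poset $P$, together with a set of pairs $(q,T)$, called conditions, where $q\in P$ and $T\subset P_{>q}$. A \emph{model} is a functor $F:P\to\Sp$ such that $F(q)\to\lim_TF$ is invertible for every condition. Models form a category $\Mod(\Sigma)$.

A functor $\Mod(\Sigma)\to\Sp$ is \emph{finite} if it is of the form $\Hom(N,-)$ for a finite diagram $N:P\to\Sp$. A \emph{presented category} is a category $\Mod(\Sigma)$ with its class of finite functors, considered up to equivalence.
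\end{definition}

The condition $(q,\emptyset)$ says that $F(q)=0$, and the condition $(q,\{q'\})$ inverts an arrow. The category $\Mod(\Sigma)$ is the right orthogonal of finitely many finite diagrams. By \cite{Nee}, a natural transformation between finite functors is represented by a roof of maps of finite diagrams. So its fibre is again finite, and the finite functors are generated by the evaluations under shifts and fibres.

For a presented category $\A$ and a field $\K$ of characteristic different from $\ell$, let $\A_\K$ be the category of $\K$--module objects in $\A$. It is the category of models with values in $D(\K)$.

\subsection{Operations on presented categories}

For a finite poset $X$, let $\widetilde X\in\Sp$ be the fibre of $\Sigma^\infty_+|X|\to\Sph$.

\begin{lemma}\label{lem:spaces}
Every finite diagram $N:P\to\Sp$ is a shift of $\widetilde X$, for some functor $X$ from $P$ to finite posets.
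\end{lemma}

\begin{proof}
Let $\Sph_q$ be the diagram corepresenting evaluation at $q$. Every finite diagram is obtained from $0$ by finitely many cones on maps from shifts of the $\Sph_q$. The diagram $0$ is realized by a point. It suffices to realize the cone of a map $\alpha:\Sph_q[j]\to\widetilde X$.

Adding two incomparable top elements to every $X(q')$ suspends $\widetilde X$. Multiplying $\alpha$ by a power of $\ell$ does not change its cone. So we may assume that $\alpha$ comes from a map of spaces $S^j\to|X(q)|$. By simplicial approximation, it comes from a monotone map $u:T\to X(q)$, where $T$ is the face poset of a triangulation of $S^j$.

For $q'\geq q$, put $X'(q')=X(q')\sqcup T\sqcup\{\ast\}$. Here each $\tau\in T$ is placed below $\ast$, and below every element of $X(q')$ which is greater than or equal to the image of $u(\tau)$. For the other $q'$, put $X'(q')=X(q')$. This attaches a cone on $T$ over $P_{\geq q}$, so $\widetilde{X'}\cong\cone(\alpha)$.
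\end{proof}

\begin{lemma}\label{lem:evaluation}
Let $H$ be a finite functor on a presented category. There is a sketch for the same presented category in which a shift of $H$ is an evaluation.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:spaces} we may assume that $H=\Hom(\widetilde X,-)$. Let $J$ be the poset of pairs $(q,x)$ with $x\in X(q)$, where $(q,x)\leq(q',x')$ if $q\leq q'$ and the image of $x$ is at most $x'$. Let $\pi:J\to P$ be the projection. The poset $\pi^{-1}(P_{\leq q})$ deformation retracts onto $X(q)$, naturally in $q$. So the left Kan extension along $\pi$ of the constant diagram is $\Sigma^\infty_+|X|$, and
\begin{equation}\label{eq:weighted}
H(F)[-1]\cong\fib\Big(\lim_PF\to\lim_J\pi^\ast F\Big).
\end{equation}
We enlarge the sketch in four steps, each time taking the order generated by the stated relations.
\begin{enumerate}
\item Add a copy $J_0$ of $J$, with $j_0<\pi(j)$, and the conditions $(j_0,\{\pi(j)\})$.
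\item Add a copy $J_1$ of $J$, with $j_0<j_1$, and the conditions $(j_0,\{j_1\})$. Call the resulting poset $P'$.
\item Add an element $z$ below $J_1$, and the condition $(z,\emptyset)$.
\item Add a minimum $o$, and the condition $(o,P'\cup\{z\})$.
\end{enumerate}
At each step, the new conditions say exactly that the diagram is a Kan extension of its restriction: a right one in (1) and (4), and a left one in (2) and (3). So the category of models is unchanged \cite[Proposition 4.3.2.15]{Lur}.

On $P'$ the extension of $F$ is $\varpi^\ast F$, where $\varpi:P'\to P$ is given by $\pi$ on $J_0$ and $J_1$. The poset $\varpi^{-1}(P_{\leq q})$ is contractible, as $j_1\mapsto j_0$ retracts it onto a poset with maximum $q$. Hence $\lim_{P'}\varpi^\ast F=\lim_PF$. Finally, $P'\cup\{z\}$ is the union of the upward closed subsets $P'$ and $J_1\cup\{z\}$, which meet in $J_1$. So the value at $o$ is \eqref{eq:weighted}. All the new evaluations are finite, so the class of finite functors is unchanged too.
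\end{proof}

An exact functor between presented categories will be called \emph{finite} if it pulls back finite functors to finite functors.

\begin{lemma}\label{lem:operations}
Let $\A$ be presented, let $H:\A\to\Sp$ be finite, and let $F,F':\A\to\A'$ be finite functors to a presented category. The following categories are presented:
\begin{enumerate}
\item[(a)] the full subcategory on which $H$ vanishes;
\item[(b)] the category of triples $(X\in\A,\ W\in\Sp,\ W\to H(X))$;
\item[(c)] the category of pairs $(X\in\A,\ FX\to F'X)$, and its full subcategory on which the arrow is invertible.
\end{enumerate}
In each case the finite functors are generated by those of $\A$, together with $W$ in case \textup{(b)}.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:evaluation}, we may take $H$ to be evaluation at some $q$. For (a), add the condition $(q,\emptyset)$. For (b), add a new minimal element below $P_{\geq q}$.

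For (c), let $P'$ be the poset of a sketch for $\A'$, and put $Z=FX\times F'X$. We first present the category of triples $(X,\ W:P'\to\Sp,\ W\to Z)$. Choose the values of $W$ one at a time, starting from the top of $P'$. At the element $q$, the new datum is an object $W(q)$ with a map to
\[
\Big(\lim_{P'_{>q}}W\Big)\times_{\lim_{P'_{>q}}Z}Z(q).
\]
This is a finite functor of the earlier data, so (b) applies. Now use (a) to make $W\to FX$ invertible, and, if desired, $W\to F'X$ as well.
\end{proof}

Products of presented categories are presented, by the disjoint union of the sketches. So are tensor products: take the product of the posets, and impose the conditions in each variable separately.

\subsection{Embedding in the cube}

\begin{proposition}\label{prop:cube}
Let $\A=\Mod(\Sigma)$, where $P$ has underlying set $\{1,\dots,m\}$. There is a set $\cR$ of faces of $\square^m$, independent of $\K$, such that
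\[
\A_\K\cong\{X\in D(C):\ \Hom(D_r,X)=0\text{ for all }r\in\cR\}.
\]
Under this equivalence, evaluation at $q\in P$ is evaluation at the vertex $\{q\}$.
\end{proposition}

\begin{proof}
Let $\sd P\subset\square^m$ be the poset of non-empty chains of $P$. Let $\cR$ consist of:
\begin{enumerate}
\item[(i)] the vertices which are not in $\sd P$;
\item[(ii)] the edges joining two chains with the same maximum;
\item[(iii)] the faces $[\{q\},\{q\}\cup T]$, for each condition $(q,T)$.
\end{enumerate}
Vanishing on (i) says that $X$ is the extension by zero of a diagram on $\sd P$.

Consider $\max:\sd P\to P$. Among the chains in $P_{\leq q}$, those containing $q$ are cofinal, and they form a poset with minimum $\{q\}$. So if $X$ inverts the edges (ii), its left Kan extension along $\max$ has value $X(\{q\})$ at $q$. It follows that $\max^\ast$ is fully faithful, and that its image consists of the diagrams inverting (ii).

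Suppose that $X$ comes in this way from $F:P\to D(\K)$. Its total fibre over a face (iii) is the fibre of $F(q)\to\lim_{\sd T}\max^\ast F$. By full faithfulness for the poset $T$, this limit is $\lim_TF$.
\end{proof}

\section{A category with a wandering object}\label{sec:example}

Fix a prime $p\neq\ell$. The closure of the subgroup generated by $p$ in $\Z_\ell^\times$ is infinite, hence open. Choose $a\geq1$ such that it contains $1+\ell^a\Z_\ell$, and let $\nu$ be its index. For $p=2$ and $\ell=3$ we can take $a=1$, and $\nu=1$.

\subsection{The construction}

Let
\[
G=\langle x,y\mid yxy^{-1}=x^p\rangle=\Z[1/p]\rtimes\Z,\qquad s=x^{\ell^{a-1}}-1 .
\]
Let $\U\subset\Fun(BG,\Sp)$ be the full subcategory on which $s$ acts invertibly. Let $\U^{(2)}\subset\Fun(BG\times BG,\Sp)$ be the one on which both copies of $s$ do. The space $BG$ is a finite complex, the mapping torus of a self-map of the circle of degree $p$. Local systems on a finite complex are diagrams on its face poset which invert all arrows. So by Lemma \ref{lem:operations}(a), $\U$ and $\U^{(2)}$ are presented, and their finite functors are generated by the underlying spectrum.

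We need an object and a functor.
\begin{itemize}
\item Let $G$ act on $\Z/\ell^a$ and $\Z/\ell^{a-1}$, with $x$ adding $1$ and $y$ multiplying by $p$. Put
\[
R=\fib\big(\Sigma^\infty_+\Z/\ell^a\to\Sigma^\infty_+\Z/\ell^{a-1}\big).
\]
Its underlying spectrum is a finite sum of copies of $\Sph$. On its homology, $s$ acts as $\zeta-1$ for a primitive $\ell$--th root of unity $\zeta$. This is a unit once $\ell$ is inverted, so $R\in\U$.
\item The endomorphism $\varphi$ of $G$ given by $x\mapsto x^\ell$, $y\mapsto y$ is injective, and its image has index $\ell$. Let $I$ be induction along $\varphi$. The underlying spectrum of $IM$ is $M^{\oplus\ell}$, and $\varphi(s)$ acts on each summand as $s$. Since $s$ divides $\varphi(s)$, we get a finite functor $I:\U\to\U$.
\end{itemize}
Write $I_1$ and $I_2$ for the commuting endofunctors of $\U^{(2)}$ given by applying $I$ in either variable.

\begin{definition}\label{def:J}
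An object of $\J$ is a triple $(M',M'',M)\in\U\times\U\times\U^{(2)}$, together with an isomorphism
\[
\theta:\ (R\boxtimes M')\oplus I_1M\ \xrightarrow{\ \cong\ }\ (M''\boxtimes R)\oplus I_2M .
\]
Let $N$ denote the source of $\theta$. The functor $\Psi:\J\to\J$ sends this object to $(IM',IM'',N)$, with the isomorphism
\[
(R\boxtimes IM')\oplus I_1N\xrightarrow{\ 1\oplus I_1\theta\ }(R\boxtimes IM')\oplus(IM''\boxtimes R)\oplus I_1I_2M=(IM''\boxtimes R)\oplus I_2N .
\]
\end{definition}

\begin{definition}\label{def:A}
Let $\A$ be the category of pairs $(X\in\J,\ X\to\Psi X)$. Let $E\in\A$ be the object $(R,R,0,\mathrm{id})$ of $\J$, equipped with the zero map.
\end{definition}

By Lemma \ref{lem:operations}(c), $\J$ is presented, and its finite functors are generated by the underlying spectra of $M'$, $M''$ and $M$. Hence $\Psi$ is finite, and $\A$ is presented too. The three generating functors take finite values on $E$. So $E$ is a finite model in any sketch for $\A$.

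\begin{center}
\emph{For the rest of this section, $\K=\overline{\F}_p$, and $\U$, $\J$, $\A$, $R$, $E$ denote their base changes to $\K$.}
\end{center}
All the functors above preserve colimits, so these are given by the same definitions with $D(\K)$ in place of $\Sp$.

\subsection{The cyclotomic tower}

We have $\K G=\cO\rtimes\Z$, where $\cO=\K[x^{\pm1/p^\infty}]$. For $j\geq1$, let $h_j(x)$ be the cyclotomic polynomial of order $\ell^{a+j-1}$. Let $Z_j\subset\K$ be its set of roots, and $R_j$ the ring of functions on $Z_j$. Then $R\cong R_1$, and
\begin{equation}\label{eq:frobenius}
yh_jy^{-1}=h_j^p,\qquad\varphi(h_j)=h_{j+1}.
\end{equation}
The first identity is where the characteristic enters. It gives two endofunctors of $D(\K G)$:
\[
\Gamma_jM=\fib(M\to M[h_j^{-1}]),\qquad\Lambda_jM=R_j\otimes_\cO M .
\]
By the second identity, $\Gamma_{j+1}I\cong I\Gamma_j$. As $h_1$ divides $\varphi(s)$, we have $\Gamma_1I=0$ on $\U$. Moreover $\Gamma_1R=R$, and $\Gamma_jR=0$ for $j>1$. The same formulae hold for the $\Lambda_j$.

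The kernel of $\cO\to R_j$ is the increasing union of the principal ideals $(h_j^{1/p^i})$. It is flat and equal to its square, so $R_j\otimes_\cO R_j=R_j$. (This is a general feature of perfect rings; see \cite{BS}.) Consequently $D(R_j\rtimes\Z)$ is the full subcategory of $D(\K G)$ of complexes whose cohomology is killed by this kernel. By \eqref{eq:frobenius}, it is enough that the cohomology be killed by $h_j$. The same statements hold in two variables.

Let $C_j$ be the homotopy quotient of $Z_j$ by $\zeta\mapsto\zeta^p$. It is a disjoint union of $\nu$ circles, and
\[
D(R_j\rtimes\Z)=\Loc(C_j):=\Fun(C_j,D(\K)).
\]
The map $\zeta\mapsto\zeta^\ell$ induces $f:C_{j+1}\to C_j$, and $I$ restricts to $f^\ast$. By the choice of $a$, each fibre of $Z_{j+1}\to Z_j$ lies in a single Frobenius orbit. So $f$ is bijective on components and has degree $\ell$ on each. In particular,
\begin{equation}\label{eq:homology}
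f:C_{j+1}\to C_j\ \text{ is an isomorphism on $\K$--homology, for }j\geq1 .
\end{equation}
Let $C_0$ be a point, and $f:C_1\to C_0$ the constant map. For this map, $f^\ast=R\otimes-$.

\subsection{Splitting off the levels}

Let $X=(M',M'',M,\theta)\in\J$. For $i,j\geq1$, put
\[
X_{0j}=\Gamma_jM',\qquad X_{i0}=\Gamma_iM'',\qquad X_{ij}=(\Gamma_i\otimes\Gamma_j)M .
\]
Let $T$ denote $R\otimes-$ at level $0$, and $I$ at positive levels. Applying $\Gamma_i\otimes\Gamma_j$ to $\theta$ gives isomorphisms
\begin{equation}\label{eq:theta}
\theta_{ij}:\ T_1X_{i-1,j}\ \cong\ T_2X_{i,j-1},\qquad i,j\geq1 .
\end{equation}
These only relate pieces with the same total level. So for each $d\geq1$, the $X_{ij}$ with $i+j=d$ form an object $X_d\in\J$, with a natural map $X_d\to X$. Let $\J_d$ be the full subcategory on which this map is invertible. The formulae for $\Gamma_jI$ and $\Gamma_jR$ give
\begin{equation}\label{eq:shift}
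(\Psi X)_{d+1}\cong\Psi(X_d),\qquad d\geq1 .
\end{equation}
Let $Y_d$ be the homotopy colimit of the zigzag
\begin{equation}\label{eq:zigzag}
C_0\times C_d\xleftarrow{f\times1}C_1\times C_d\xrightarrow{1\times f}C_1\times C_{d-1}\xleftarrow{f\times1}\ \cdots\ \xleftarrow{f\times1}C_d\times C_1\xrightarrow{1\times f}C_d\times C_0 .
\end{equation}
Its vertex spaces are the $C_i\times C_j$ with $i+j=d$. Its edge spaces are those with $i+j=d+1$ and $i,j\geq1$. For example, $Y_1$ is the join $C_1\ast C_1$.

\begin{lemma}\label{lem:factors}
The $\J_d$ are mutually orthogonal direct factors of $\J$, with projections $X\mapsto X_d$. There are equivalences $\J_d\cong\Loc(Y_d)$, and the underlying object of $E$ is the constant local system on $Y_1$.
\end{lemma}

\begin{proof}
We claim that for $i\geq1$ and $j\geq0$, the cohomology of $X_{ij}$ is killed by $h_i(x_1)$, where $x_1$ is the first copy of $x$. Indeed, $h_i(x_1)$ kills the cohomology of $T_1X_{i-1,j+1}$. For $i=1$ this is because $h_1$ kills $R$, and for $i>1$ it follows by induction. By \eqref{eq:theta}, this object is $T_2X_{ij}$, which as a $\K[x_1]$--module is a sum of a positive number of copies of $X_{ij}$. This proves the claim. The same argument applies to the second variable.

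Thus $X_{ij}\in\Loc(C_i\times C_j)$. Pieces with different indices have disjoint supports, so for an object of $\J_d$ the isomorphism $\theta$ is equivalent to the collection of the $\theta_{ij}$. Therefore $\J_d$ is the limit of the categories of local systems over \eqref{eq:zigzag}, which is $\Loc(Y_d)$. The statement about $E$ is immediate.

The functor $X\mapsto X_d$ is right adjoint to the inclusion of $\J_d$. Using the $\Lambda_j$ instead of the $\Gamma_j$ gives a left adjoint $X\mapsto X^d$. Since $\Lambda_j\Gamma_j=\Lambda_j$, we have $X^d=(X_d)^d=X_d$. So the composite $X_d\to X\to X^d$ is invertible, which means that $\J_d$ is a direct factor. Finally, $(X_d)_{d'}=0$ for $d'\neq d$.
\end{proof}

\begin{lemma}\label{lem:equivalence}
For every $d\geq1$, the functor $\Psi:\J_d\to\J_{d+1}$ is an equivalence.
\end{lemma}

\begin{proof}
Let $Y'\subset Y_{d+1}$ be the first segment of the zigzag, that is, the homotopy colimit of
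\[
C_0\times C_{d+1}\longleftarrow C_1\times C_{d+1}\longrightarrow C_1\times C_d .
\]
Define $g:Y_{d+1}\to Y_d$ as follows. It maps $Y'$ to the vertex space $C_0\times C_d$, by $1\times f$, $f\times f$ and $f\times1$ on the three terms. On all the other vertex and edge spaces it is $f\times1$. Then $\Psi=g^\ast$: the two summands of $1\oplus I_1\theta$ in Definition \ref{def:J} correspond to the first edge and to the remaining edges, respectively.

We first compare fundamental groups. Take a loop in the first factor of a vertex space $C_i\times C_j$, with $i\geq1$. It lifts to the edge space $C_i\times C_{j+1}$, so it is freely homotopic to a loop in the first factor of $C_{i-1}\times C_{j+1}$. Since $C_0$ is a point, it is null-homotopic by induction. The same holds for the second factor. So all vertex groups map trivially, and $\pi_1(Y_d)$ is the fundamental group of the graph obtained by applying $\pi_0$ to \eqref{eq:zigzag}. That graph is a subdivision of the complete bipartite graph $K_{\nu,\nu}$, and in particular is connected. On these graphs, $g$ contracts $\nu$ disjoint trees. Hence $g$ is an isomorphism on $\pi_1$.

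We now compare homology. By \eqref{eq:homology}, the map $C_1\times C_{d+1}\to C_1\times C_d$ is a $\K$--homology equivalence. Hence so is $C_0\times C_{d+1}\to Y'$, and therefore so is $Y'\to C_0\times C_d$. On every other vertex or edge space, $g$ is a $\K$--homology equivalence by \eqref{eq:homology}. The local system $\K[\pi_1Y_d]$ is constant on each component of each of these pieces. By Mayer--Vietoris, $g$ induces an isomorphism on the $\K$--homology of universal covers.

By the Eilenberg--Moore theorem, $C_\ast(\Omega Y_{d+1};\K)\to C_\ast(\Omega Y_d;\K)$ is then a quasi-isomorphism. Local systems are modules over these algebras, so $g^\ast$ is an equivalence.
\end{proof}

\subsection{The inverse Serre functor}

By Proposition \ref{prop:cube}, $\A=D(A)$ for a localization $A$ of the smooth algebra $C$. So $A$ is smooth. For a compact object $K\in\A$ and any $Z\in\A$, smoothness gives
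\begin{equation}\label{eq:serre}
\Hom(K,S^{-1}Z)\cong\Hom_{A^e}(A,\,Z\otimes_\K K^\vee)=\Nat\big(\mathrm{id},\ \Hom(K,-)\otimes_\K Z\big),
\end{equation}
where $\Nat$ denotes morphisms of $\K$--linear functors.

\begin{proposition}\label{prop:wandering}
We have $\Ext_\A^\ast(E,E)\cong H^\ast(C_1\ast C_1;\K)$, and $\Ext_\A^\ast(E,S^{-j}E)=0$ for all $j\geq1$.
\end{proposition}

\begin{proof}
Morphisms in $\A$ are computed by
\begin{equation}\label{eq:homs}
\Hom_\A\big((X,\alpha),(X',\alpha')\big)=\fib\big(\Hom_\J(X,X')\to\Hom_\J(X,\Psi X')\big),
\end{equation}
where the map is $u\mapsto\alpha'u-\Psi(u)\alpha$. Let $i_d:\J_d\to\A$ be the functor $Z\mapsto(Z,0)$. As the $\J_d$ are orthogonal and $\Psi$ raises $d$ by one, we obtain:
\begin{itemize}
\item $i_d$ is fully faithful, and its image $\A_d$ consists of all the objects whose underlying object lies in $\J_d$;
\item there are no non-zero morphisms from $\A_1$ to $\A_d$ for $d\geq2$.
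\end{itemize}
With Lemma \ref{lem:factors}, the first point computes $\Ext^\ast(E,E)$. By the second, it suffices to show that $S^{-1}\A_d\subset\A_{d+1}$.

Using \eqref{eq:shift}, define a functor $\kappa:\A\to\J_{d+1}$ by
\[
\kappa(X,\alpha)=\cone\big(\alpha_{d+1}:X_{d+1}\to\Psi(X_d)\big).
\]
By \eqref{eq:homs} and Lemma \ref{lem:equivalence}, for $Z\in\J_d$ and $Z'\in\J_{d+1}$ we have
\begin{equation}\label{eq:adjoints}
\Hom_\A(-,i_dZ)=\Hom(\kappa(-),\Psi Z),\qquad\Hom_\A(i_{d+1}Z',-)=\Hom(Z',\kappa(-)[-1]).
\end{equation}
Let $K_0$ be a compact object of the direct factor of $\J$ complementary to $\J_{d+1}$, and put $H(X,\alpha)=\Hom_\J(K_0,X)$. This functor preserves limits and colimits, so it is corepresented by a compact object of $\A$. Applying \eqref{eq:serre}, and then the two adjunctions \eqref{eq:adjoints}, gives
\begin{align*}
H(S^{-1}i_dZ)&\cong\Nat\big(\mathrm{id}_\A,\ H\otimes i_dZ\big)\\
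&\cong\Nat\big(\kappa,\ H\otimes\Psi Z\big)\\
&\cong\Nat\big(\mathrm{id}_{\J_{d+1}},\ (H\circ i_{d+1})\otimes\Psi Z\big)[-1].
\end{align*}
The last term vanishes, because $H\circ i_{d+1}=0$. The objects $K_0$ generate the complementary factor. So the underlying object of $S^{-1}i_dZ$ lies in $\J_{d+1}$, as required.
\end{proof}

\section{Localization and wrapped Floer cohomology}\label{sec:localization}

\subsection{Localizing on both sides}

\begin{theorem}\label{thm:realization}
Let $\A$ be a presented category, $E\in\A$ a non-zero finite model, and $\cP$ a finite set of primes not containing $\ell$. For all sufficiently large $n$, there is a simply connected Weinstein domain $M$ of dimension $2n$, with $c_1(M)=0$, and a cocore $L\subset M$, such that
\begin{equation}\label{eq:formula}
HW^\ast(L,L;\K)\cong\bigoplus_{j\geq0}\Ext^\ast_{\A_\K}\big(E_\K,\,S^{-j}E_\K[j(n-1)]\big)
\end{equation}
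for every field $\K$ whose characteristic belongs to $\cP$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:evaluation}, we may choose a sketch in which a shift of $\Hom(E,-)$ is evaluation at an element $o$. Let $m$ and $\cR$ be as in Proposition \ref{prop:cube}. The vertex $r_0=\{o\}$ is not in $\cR$, since $E\neq0$. Take $k=n-m$ so large that Proposition \ref{prop:completion} holds over $\F_p$ for all $p\in\cP$. It then holds over all extensions of these fields.

Let $M$ be obtained from $\overline M$ by removing the critical handles indexed by $\cR$, and let $L=L_{r_0}$. The domain $M$ is $(n-2)$--connected, so it is simply connected and $H^2(M)=0$.

By (F4) and Proposition \ref{prop:completion}, a module over $\W(M)$ is an object $X\in D(C)$ with a map $C^![n-1]\otimes_CX\to X$, such that $\Hom(D_r,X)=0$ for all $r\in\cR$. By Proposition \ref{prop:cube}, the last condition says that $X\in\A_\K$. Write $\A_\K=D(A)$, where $C\to A$ is the corresponding localization. Then $A\otimes_CA=A$, and so
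\[
A^!=\Hom_{C^e}(C,A^e)=A\otimes_CC^!\otimes_CA .
\]
Hence for $X\in\A_\K$, a map $C^![n-1]\otimes_CX\to X$ is the same as a map $A^![n-1]\otimes_AX\to X$. This shows that $\W(M)$ is equivalent to $T_A(A^![n-1])$. The cocore $L$ corresponds to the module induced from $A\otimes_CD_{r_0}$, which is a shift of $E_\K$. Adjunction now gives \eqref{eq:formula}.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Wrapped Floer cohomology commutes with field extensions, so it is enough to consider $\K=\overline{\F}_p$ for $p\in\cP$.

First suppose that $\cP=\{p\}$, and choose any prime $\ell\neq p$. Apply Theorem \ref{thm:realization} to the pair $(\A,E)$ of Definition \ref{def:A}. By Proposition \ref{prop:wandering},
\[
HW^\ast(L,L;\K)\cong H^\ast(C_1\ast C_1;\K).
\]
As $C_1$ consists of $\nu$ circles, this has dimension $1+(2\nu-1)^2$. For $p=2$ and $\ell=3$ we have $\nu=1$, and $C_1\ast C_1=S^3$.

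In general, choose $\ell\notin\cP$, and let $(\A^{(p)},E^{(p)})$ be the pair associated with $p\in\cP$. Apply Theorem \ref{thm:realization} to the tensor product of the $\A^{(p)}$, and the external product $E$ of the $E^{(p)}$. For smooth algebras $(A\otimes A')^!=A^!\otimes A'^!$, so
\[
\Ext^\ast(E_\K,S^{-j}E_\K)\cong\bigotimes_{p\in\cP}\Ext^\ast\big(E^{(p)}_\K,S^{-j}E^{(p)}_\K\big).
\]
For $j\geq1$, the factor indexed by the characteristic of $\K$ vanishes. For $j=0$, each factor is the endomorphism algebra of a non-zero finite-dimensional diagram on a finite poset. It is therefore non-zero and finite-dimensional.
\end{proof}

\section{Remarks and open questions}\label{sec:questions}

\subsection{Reeb chords and properness}
In our example over $\F_2$, the group $HW^\ast(L,L)$ has one more generator than $H^\ast(L)$. So $\partial L$ does have Reeb chords, but the rank of wrapped Floer cohomology accounts for only one of them. There is no conflict with Ganatra's theorem: the module corresponding to $L$ is the sum of the $S^{-j}E[j(n-1)]$, which is infinite-dimensional. What the example shows is that in his theorem one cannot always take $K=L$. We do not know whether the map $H^\ast(L;\F_p)\to HW^\ast(L,L;\F_p)$ can be an isomorphism.

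\subsection{Integer coefficients}
The proof uses the relation $yxy^{-1}=x^p$ in characteristic $p$ to remove the infinitesimal neighbourhoods of the sets $Z_j$. Each prime thus needs its own generator, and we can only treat finitely many at once. It remains open whether $HW^\ast(L,L;\Z)$ can be a non-zero finitely generated abelian group of positive rank.

\subsection{Symplectic cohomology, and low dimensions}
The closed-string version of the question \cite[Question 2]{Gan21} is not settled here. Our argument controls the orbit of a single object, whereas symplectic cohomology sees the whole category. Finally, the dimension of $M$ depends on the size of a sketch, and we have made no attempt to estimate it. It would be interesting to know whether the alternative holds for Weinstein domains of dimension four, such as the Milnor fibres of \cite{Kea}.

\end{document}
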